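\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Critical mass blowup for relativistic Vlasov--Poisson]{Critical Mass Blowup for the Relativistic Gravitational Vlasov--Poisson System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spherically symmetric relativistic gravitational Vlasov--Poisson system exactly at the sharp $L^\beta$ threshold for global existence, $3/2<\beta\le\infty$. The case $\beta=\infty$ corresponds to the Chandrasekhar mass. For every positive energy, we construct a bounded, compactly supported solution at the threshold whose whole mass collapses to a point in finite time, with
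\[
\iint |v|\,f(t)\,dx\,dv\sim \frac1{t^2}\quad\text{as }t\searrow0 .
\]
We then prove that every solution which blows up at the threshold has this rate and the same polytropic profile. As a consequence, $C^2$ data at the threshold never blow up, whereas continuous data can do so when $\beta<\infty$. The proofs rest on a conformal symmetry of the massless problem, which the rest mass breaks only at order $t^4$.
\end{abstract}

\section{Introduction}

\subsection{Setting of the problem}

The relativistic gravitational Vlasov--Poisson system
\begin{equation}\label{RVP}\tag{RVP}
\left\{\begin{array}{l}
\partial_tf+\dfrac{v}{\jv}\cdot\nabla_xf-\nabla\phi_f\cdot\nabla_vf=0,\qquad (x,v)\in\R^3\times\R^3,\\[2ex]
\jv=\sqrt{1+|v|^2},\qquad \phi_f=-|x|^{-1}\ast\rho_f,\qquad \rho_f=\displaystyle\int f\,dv,
\end{array}\right.
\end{equation}
describes a collisionless cloud of relativistic particles under Newtonian attraction. It is the kinetic counterpart of Chandrasekhar's model of a white dwarf. At large momenta the kinetic and potential energies scale in the same way, so that a heavy enough cloud can collapse. Glassey and Schaeffer \cite{GS} proved that small spherically symmetric solutions are global, and that those of negative energy blow up in finite time. This paper is about the borderline between the two regimes.

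We call $g\ge0$ \emph{admissible} if it is bounded, compactly supported, and invariant under simultaneous rotations of $x$ and $v$. With $r=|x|$ and $m_g(r)=\int_{|x|<r}\rho_g$, Newton's theorem gives $\nabla\phi_g=m_g(r)x/r^3$, which is a Lipschitz field. A \emph{solution} of \eqref{RVP} is a family of admissible functions $f(t)$, with supports bounded locally uniformly in time and with a continuous field, which is constant along the characteristics
\[
\dot x=v/\jv,\qquad \dot v=-\nabla\phi_f(t,x).
\]
The Cauchy problem is uniquely solvable in this class, and $C^1$ data give the usual classical solutions. A solution continues as long as
\[
P(t)=\sup\{|v|:(x,v)\in\supp f(t)\}
\]
stays bounded; see Proposition \ref{p:cauchy}. The flow conserves the distribution function of $f$ and the energy $E$. Here
\[
E(g)=\iint\jv g-U(g),\qquad U(g)=\int_0^\infty\frac{m_g\,dm_g}{r}=\frac12\int_0^\infty\frac{m_g^2}{r^2}\,dr .
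\]
We also need the massless quantities
\[
K(g)=\iint|v|g,\qquad H(g)=K(g)-U(g).
\]

Let us recall what is known about the threshold. Fix $\beta\in(3/2,\infty]$ and put
\[
k=\frac1{\beta-1}\in[0,2),\qquad n=k+3,\qquad F(e)=(-1-e)_+^k,
\]
where $F$ is the indicator function of $\{e<-1\}$ if $k=0$. There is a unique nonzero admissible solution $Q$ of
\begin{equation}\label{e:Q}
Q(x,v)=F\big(|v|+\phi_Q(x)\big),
\end{equation}
and its density is a Lane--Emden polytrope of index $n$. It satisfies $H(Q)=0$ and is optimal in the inequality
\begin{equation}\label{e:GN}
U(g)\le\mathcal N(g)K(g),\qquad
\mathcal N(g)=\Big(\frac{\|g\|_{L^1}}{\|Q\|_{L^1}}\Big)^{\frac{2-k}3}\Big(\frac{\|g\|_{L^\beta}}{\|Q\|_{L^\beta}}\Big)^{\frac{1+k}3}.
\end{equation}
See Lemou, M\'ehats and Rapha\"el \cite{LMR08} and Young \cite{Y}; a proof is included in Section \ref{s:ground}.

Solutions with $\mathcal N<1$ are global, and blowup occurs for values of $\mathcal N>1$ arbitrarily close to $1$. See Kiessling and Tahvildar-Zadeh \cite{KTZ}, and also \cite{LMR09,Y}. There are stable steady states below the threshold \cite{LMR09}. Just above it, there is a stable self-similar collapse \cite{LMR08}, for which $K(f(t))$ grows like the inverse of the time to blowup. None of these results covers the case $\mathcal N=1$. This gap is pointed out in \cite[Remark 1.2]{KTZ} for the endpoint $\beta=3/2$, and it is present for every $\beta$.

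\subsection{Statement of main results}

The symmetry $f\mapsto a^{-2}f(t/a,x/a,v)$ preserves $\mathcal N$ and multiplies the mass by $a$. Hence there is no loss in calling $f$ \emph{critical} when
\[
\|f\|_{L^1}=\|Q\|_{L^1}=:M,\qquad \|f\|_{L^\beta}=\|Q\|_{L^\beta}.
\]
By \eqref{e:GN}, a critical solution has $E>H\ge0$. We place the singularity at $t=0$ and consider solutions on $(0,T]$. Replacing $f$ by $f(T-t,x,-v)$ gives a collapse forward in time. Finally, set
\[
J_Q=\iint|x|^2|v|\,Q+\int_0^\infty r\,m_Q\,dm_Q .
\]

\begin{theorem}[Existence of critical blowup solutions]\label{t:exist}
Let $3/2<\beta\le\infty$ and $E_0>0$, and put $\ell=E_0/J_Q$. There exist $T,C>0$ and a critical solution $f$ of \eqref{RVP} on $(0,T]$, of energy $E_0$, such that
\[
\supp f(t)\subset\{|x|\le Ct^2,\ |v|\le Ct^{-2}\}
\]
and
\begin{equation}\label{e:profile}
f\Big(t,\ell t^2y,\frac{w}{\ell t^2}\Big)\to Q(y,w)\quad\text{in }L^1\big((1+|w|)\,dy\,dw\big)\text{ as }t\searrow0.
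\end{equation}
If $\beta<\infty$, then $f$ is continuous.
\end{theorem}

\noindent{\bf Comments on Theorem \ref{t:exist}}

\smallskip
1. \emph{The hidden symmetry}: System \eqref{RVP} is not Lorentz invariant. In spherical symmetry, however, it is the Vlasov--Maxwell system with the sign of the force reversed. For massless particles it therefore inherits the classical conformal invariance of Maxwell's equations. Inversion in the light cone turns $Q$ into the explicit collapsing solution \eqref{e:S} of the massless problem. We show that this solution survives the introduction of the rest mass.

\smallskip
2. \emph{Related constructions}: For the four-dimensional nonrelativistic Vlasov--Poisson system, an exact pseudo-conformal symmetry provides the critical blowup solution, which is classified in \cite{LMR07}. Krieger, Lenzmann and Rapha\"el \cite{KLR09} treated a term breaking this symmetry as a decaying perturbation in conformal variables, for the Hartree equation; see also \cite{BCD,RS}. We use that technique, together with Merle's compactness method \cite{M90}. The contraction rate $t^2$ also occurs for the half-wave equation \cite{KLR13}. The main additional task here is to confine each particle, so that the limit has bounded momenta.

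\smallskip
3. \emph{Chandrasekhar's mass}: If $\beta=\infty$, the normalization $0\le f\le1$ is the exclusion principle and $M$ is the Chandrasekhar mass. Thus a collisionless degenerate star can collapse at exactly this mass.

\medskip
Our second result shows that no other rate or profile is possible at the threshold.

\begin{theorem}[Universality of the critical collapse]\label{t:univ}
Let $3/2<\beta\le\infty$. Let $f$ be a critical solution on $(0,T]$, of energy $E$, which does not extend to $t=0$. Then $f(t)$ is equimeasurable with $Q$ and supported in $\{|x|<t\}$, and \eqref{e:profile} holds with $\ell=E/J_Q$. Moreover, as $t\searrow0$,
\[
t^2K(f(t))\to\frac{K(Q)J_Q}{E},\qquad P(t)\sim t^{-2},\qquad\|\rho_f(t)\|_{L^\infty}\sim t^{-6}.
\]
\end{theorem}

\begin{theorem}[Smooth critical data are global]\label{t:smooth}
Let $3/2<\beta\le\infty$, and let $f_0$ be admissible, critical and continuous. Assume that
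\[
\omega(\delta):=\sup\{f_0(z):\operatorname{dist}(z,\{f_0=0\})\le\delta\}=o(\delta^k)\quad\text{as }\delta\to0 .
\]
Then the solution is global in both time directions. This applies to all $C^2$ data, to all $C^1$ data if $\beta\ge2$, and to all continuous data if $\beta=\infty$.
\end{theorem}

\noindent{\bf Comments on Theorems \ref{t:univ} and \ref{t:smooth}}

\smallskip
1. \emph{The rate}: The critical collapse is strictly faster than the self-similar one of \cite{LMR08}. Theorem \ref{t:univ} is a counterpart, for the rate and the profile, of Merle's classification of minimal mass blowup for NLS \cite{M93}.

\smallskip
2. \emph{What is not proved}: We do not prove that the solution of Theorem \ref{t:exist} is unique. For $3/2<\beta<2$, Theorem \ref{t:smooth} shows that it is not $C^2$, but we do not know whether it is $C^1$. We do not treat nonsymmetric solutions, nor the endpoint $\beta=3/2$, where the optimizer has infinite radius.

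\subsection*{Outline and notation}
Section \ref{s:exist} contains the proof of Theorem \ref{t:exist}, and Section \ref{s:univ} those of Theorems \ref{t:univ} and \ref{t:smooth}. The properties of $Q$ and the Cauchy theory used there are established, independently, in Sections \ref{s:ground} and \ref{s:cauchy}.

We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ if also $b\lesssim a$. In Section \ref{s:exist} the constants depend only on $\beta$ and $\ell$. In Section \ref{s:univ} they may depend on the solution. We abbreviate $m=m_{f(t)}$, and a dot denotes differentiation in time or along a characteristic.

\section{Existence of critical blowup solutions}\label{s:exist}

\subsection{Two preliminary results}

For a solution $f$, define
\[
G=\iint x\cdot v\,f,\qquad J=\iint r^2\jv f+\int_0^\infty r\,m\,dm,\qquad D=\iint\frac f{\jv}.
\]
The following facts are proved in Section \ref{s:cauchy}.

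\begin{prop}[Cauchy theory and virial identities]\label{p:cauchy}\
\begin{enumerate}
\item[(i)] An admissible datum generates a unique maximal solution, and $P$ is unbounded near each finite endpoint of its lifespan. On a time interval where $\rho_f\le A$, the field is Lipschitz in $(t,x)$ with constant $CA$. Continuous data give continuous solutions, and $C^1$ data give $C^1$ solutions.
\item[(ii)] If $K(f(t))\le K_*$ on $[t_1,t_2]$, then $P(t)\le C(1+P(t_2)+K_*)$ on this interval, where $C$ depends only on $\|f\|_{L^\infty}$.
\item[(iii)] We have $\dot E=0$, $\dot G=E-D$ and $\dot J=2G$.
\end{enumerate}
\end{prop}

The massless energy controls the distance to $Q$ once the scale has been fixed. This is proved in Section \ref{s:ground}.

\begin{prop}[Coercivity]\label{p:coer}
Let $A>0$. Suppose that $g$ is admissible, equimeasurable with $Q$, supported in $\{|y|,|w|\le A\}$, and that $\iint|y|^2g=\iint|y|^2Q$. Then
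\[
\|\rho_g-\rho_Q\|_{L^2}+\|g-Q\|_{L^1}\le C_A\,H(g)^{1/2}.
\]
\end{prop}

\subsection{Reformulation of the problem}

Fix $\ell>0$. In the cone $r<t$ we set
\[
y=\frac{x}{\ell(t^2-r^2)},\qquad R=|y|,
\]
\[
p=\ell\big[(t^2+r^2)\jv-2t\,x\cdot v\big],\qquad p_0=\ell\big[(t^2+r^2)|v|-2t\,x\cdot v\big].
\]
The weight $p$ is the one associated with the Morawetz vector field. Since $\jv-|v|\le1/\jv$,
\begin{equation}\label{e:p}
p\ge\ell(t-r)^2\jv,\qquad 0\le p-p_0\le\frac{2\ell t^2}{\jv}.
\end{equation}
Along a characteristic, free transport contributes $2\ell t(\jv-|v|^2/\jv)=2\ell t/\jv$ to $\dot p$. The force contributes $-\ell mr^{-2}((t^2+r^2)\dot r-2tr)$. Hence, for a.e.\ $t$,
\begin{equation}\label{e:char}
\dot R=\frac{(t^2+r^2)\dot r-2tr}{\ell(t^2-r^2)^2},\qquad
\dot p=\frac{2\ell t}{\jv}-\frac{m}{R^2}\,\dot R .
\end{equation}

The conformal inversion does not map time slices to time slices. We use the following substitute, which acts at a fixed time.

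\begin{lemma}\label{l:theta}
For each $t>0$ there is a measure preserving bijection $\Theta_t:(x,v)\mapsto(y,w)$ from $\{r<t\}\times\R^3$ onto $\R^6$, commuting with rotations, such that $y$ is as above and $|w|=p_0$.
\end{lemma}

\begin{proof}
Fix $x\ne0$ and put $a=\ell(t^2+r^2)$, $b=2\ell tr$. Let $u$ be the cosine of the angle between $v$ and $x$, and let $\vartheta$ be the azimuth of $v$ around $x$. Then $p_0=|v|(a-bu)$, so that
\[
dv=(a-bu)^{-3}p_0^2\,dp_0\,du\,d\vartheta .
\]
Since $\int_{-1}^1(a-bu)^{-3}du=2a(a^2-b^2)^{-2}$, the relation
\[
du'=a^{-1}(a^2-b^2)^2(a-bu)^{-3}du
\]
defines an increasing bijection $u\mapsto u'$ of $[-1,1]$. Let $w$ have polar coordinates $(p_0,u',\vartheta)$. Then $dw=a^{-1}(a^2-b^2)^2dv$. On the other hand,
\[
dy=\frac{R^2\partial_rR}{r^2}\,dx=\frac{t^2+r^2}{\ell^3(t^2-r^2)^4}\,dx=a(a^2-b^2)^{-2}dx .\qedhere
\]
\end{proof}

Suppose that $\supp f(t)\subset\{r<t\}$, and put $\tilde f=f(t)\circ\Theta_t^{-1}$. This function is admissible and equimeasurable with $f$, and $m_{\tilde f}(R)=m(r)$. As $1/R=\ell(t^2/r-r)$, we find
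\begin{equation}\label{e:tilde}
K(\tilde f)=\iint p_0f,\qquad U(\tilde f)=\ell t^2U(f)-\ell\int r\,m\,dm .
\end{equation}
Consequently the conformal energy $\mathcal C=\ell(t^2E-2tG+J)$ satisfies
\begin{equation}\label{e:C}
\mathcal C=H(\tilde f)+\iint(p-p_0)f,\qquad \dot{\mathcal C}=2\ell tD .
\end{equation}
The second identity follows from Proposition \ref{p:cauchy}(iii).

Our approximate solution is
\begin{equation}\label{e:S}
S(t)=F(e),\qquad e(t,x,v)=\begin{cases}p_0+\phi_Q(y)&\text{if }r<t,\\ +\infty&\text{if }r\ge t.\end{cases}
\end{equation}
Thus $S(t)=Q\circ\Theta_t$ in the cone. For massless particles the term $2\ell t/\jv$ disappears from \eqref{e:char}, and $S$ is then an exact solution.

\subsection{Uniform estimates under a bootstrap assumption}

\begin{prop}\label{p:unif}
There are $T,C>0$ with the following property. For every $t_*\in(0,T)$, the solution with $f(t_*)=S(t_*)$ exists on $[t_*,T]$ and satisfies there
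\begin{equation}\label{e:sand}
F(e+Ct^{1/3})\le f\le F(e-Ct^{1/3}),\qquad \supp f(t)\subset\{r\le Ct^2,\ |v|\le Ct^{-2}\}.
\end{equation}
\end{prop}

\begin{proof}
Particle speeds are less than $1$, so $f(t)$ stays supported in $\{r<t\}$ for $t\ge t_*$. Define a scale $\lambda(t)>0$ and a modulated particle energy by
\[
\iint R^2f(t)=\lambda^2\iint|y|^2Q,\qquad \varepsilon(t,x,v)=\lambda p+\phi_Q(y/\lambda).
\]
Let $\Omega_t=\{r<t,\ \varepsilon\le-1/2\}$. At $t=t_*$ we have $\lambda=1$, and $\varepsilon\le-1+2\ell t_*^2$ on the support, by \eqref{e:p}. We assume that
\begin{equation}\label{e:boot}
\tfrac12\le\lambda(t)\le2,\qquad\supp f(t)\subset\Omega_t\qquad\text{for }t_*\le t\le T',
\end{equation}
for some $T'\le T$. All constants below are independent of $t_*$, of $T'$, and of $T$ once $T$ is small.

\smallskip
\emph{Step 1: The conformal energy.} We have $p>0$ and $\phi_Q(y)\ge\max(\phi_Q(0),-M/|y|)$. Hence $R+p\lesssim1$ on $\Omega_t$. For small $T$, \eqref{e:p} and \eqref{e:char} then give
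\begin{equation}\label{e:Omega}
r\lesssim t^2,\qquad r\le t/2,\qquad\jv\lesssim t^{-2},\qquad|\dot R|\lesssim t^{-2}\qquad\text{on }\Omega_t .
\end{equation}
It follows that
\begin{equation}\label{e:D}
D(t)\lesssim t^6\int_{|v|\lesssim t^{-2}}\frac{dv}{|v|}\lesssim t^2 .
\end{equation}
Since $H(Q)=0$, \eqref{e:p} and \eqref{e:C} give $\mathcal C(t_*)\lesssim t_*^4$. Integrating \eqref{e:C}, we obtain $H(\tilde f)\le\mathcal C(t)\lesssim t^4$.

The function $g(y,w)=\tilde f(\lambda y,w/\lambda)$ satisfies the assumptions of Proposition \ref{p:coer} with a fixed $A$, and $H(g)=\lambda H(\tilde f)$. Therefore
\begin{equation}\label{e:close}
\|\rho_g-\rho_Q\|_{L^2}+\|g-Q\|_{L^1}\lesssim t^2 .
\end{equation}
Both densities are uniformly bounded. Using this bound for small radii and the Cauchy--Schwarz inequality for the others, we get
\begin{equation}\label{e:field}
\frac{|m_g(z)-m_Q(z)|}{z^2}\lesssim\min(z,\,t^2z^{-1/2})\le t^{4/3}\qquad\text{for all }z>0 .
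\end{equation}

\emph{Step 2: The scale.} We have $\lambda\dot\lambda\iint|y|^2Q=\iint R\dot Rf$. Let $V$ be the expression for $\dot R$ in \eqref{e:char}, with $\dot r=x\cdot v/(r\jv)$ replaced by $x\cdot v/(r|v|)$. Then
\[
V=\frac{1}{\ell^2(t^2-r^2)^2}\,\frac xr\cdot\nabla_vp_0,\qquad |\dot R-V|\lesssim\frac{t^{-2}}{\jv}\quad\text{on }\Omega_t .
\]
Let $S_\lambda=F(\lambda p_0+\phi_Q(y/\lambda))$. For fixed $x$ this is a compactly supported function of $p_0$, so $\int VS_\lambda\,dv=0$. Moreover $\|f-S_\lambda\|_{L^1}=\|g-Q\|_{L^1}$, and $|RV|\lesssim t^{-2}$ on the supports of both $f$ and $S_\lambda$. By \eqref{e:D} and \eqref{e:close},
\begin{equation}\label{e:lambda}
|\dot\lambda|\lesssim t^{-2}\big(D+\|g-Q\|_{L^1}\big)\lesssim1,\qquad|\lambda-1|\lesssim t .
\end{equation}

\emph{Step 3: Individual particles.} Put $z=R/\lambda$. We have $m(r)=m_g(z)$ and $\phi_Q'(z)=m_Q(z)/z^2$. By \eqref{e:char}, along any characteristic in the cone,
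\[
\dot\varepsilon=\dot\lambda\Big(p-\frac{z\phi_Q'(z)}{\lambda}\Big)+\frac{2\ell\lambda t}{\jv}+\frac{\dot R}{\lambda}\,\frac{m_Q(z)-m_g(z)}{z^2}.
\]
Estimates \eqref{e:Omega}, \eqref{e:field} and \eqref{e:lambda} now yield the key bound
\begin{equation}\label{e:key}
|\dot\varepsilon|\lesssim t^{-2/3}\qquad\text{as long as the characteristic lies in }\Omega_t .
\end{equation}
The right side is integrable at $t=0$. For small $T$ we conclude that $\varepsilon\le-3/4$ on $\supp f(t)$ and that $|\lambda-1|\le1/4$. This improves \eqref{e:boot}. Since \eqref{e:Omega} bounds $P$, Proposition \ref{p:cauchy}(i) and continuity show that $f$ exists and satisfies \eqref{e:boot} on $[t_*,T]$.

\smallskip
\emph{Step 4: The pointwise bound.} By \eqref{e:p} and \eqref{e:lambda}, $|e-\varepsilon|\lesssim t$ on $\Omega_t\cup\{e\le-1\}$. Consider a characteristic on which $e\le-1$ at some time in $[t_*,T]$. By \eqref{e:key} it lies in $\Omega_t$ for all $t\in[t_*,T]$, if $T$ is small. Along it,
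\begin{equation}\label{e:drift}
|e(t)-e(t_*)|\le Ct^{1/3}.
\end{equation}
Along every characteristic we have $f(t)=F(e(t_*))$, and $F$ is nonincreasing. If $f(t)>0$, then $e(t_*)<-1$, and \eqref{e:drift} gives the upper bound in \eqref{e:sand}. If $F(e(t)+Ct^{1/3})>0$, then $e(t)<-1$, and \eqref{e:drift} gives the lower bound. In the remaining cases the bounds are trivial.
\end{proof}

\subsection{Completing the proof of Theorem \ref{t:exist}}

Take $\ell=E_0/J_Q$ and $t_j\searrow0$. Let $f_j$ be given by Proposition \ref{p:unif} with $t_*=t_j$. On each interval $[\tau,T]$, $\tau>0$, the supports and the densities of $f_j$ are uniformly bounded for large $j$. The fields are thus uniformly Lipschitz in $(t,x)$.

Along a subsequence, the fields converge locally uniformly on $(0,T]\times\R^3$, and $f_j(T)$ converges weak-$*$ in $L^\infty$. The measure preserving characteristic flows then converge locally uniformly. Hence, for every $t$, $f_j(t)$ converges weak-$*$ to a function $f(t)$ which is transported by the limiting flow. Since the enclosed masses converge, the limiting field is $\nabla\phi_f$. So $f$ solves \eqref{RVP} on $(0,T]$. The bounds \eqref{e:sand} pass to the limit almost everywhere.

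At the point $(x,v)=(\ell t^2y',w'/(\ell t^2))$ we have
\[
y=\frac{y'}{1-\ell^2t^2|y'|^2},\qquad p_0=(1+\ell^2t^2|y'|^2)|w'|-2\ell t\,y'\cdot w'.
\]
Thus $e\to|w'|+\phi_Q(y')$ as $t\to0$. The rescaled functions are bounded and have uniformly bounded supports, so \eqref{e:profile} follows from \eqref{e:sand} by dominated convergence. The rescaling preserves Lebesgue measure, and the distribution function of $f(t)$ does not depend on $t$. Therefore $f(t)$ is equimeasurable with $Q$, and in particular critical.

From \eqref{e:profile} and the support bounds we obtain
\[
G(t)\to\iint y\cdot w\,Q=0,\qquad \frac{J(t)}{\ell t^2}\to J_Q,\qquad D(t)\lesssim t^2 .
\]
Proposition \ref{p:cauchy}(iii) then gives $J=Et^2+O(t^4)$. Hence $E=\ell J_Q=E_0$.

Finally, let $\beta<\infty$. Then $F$ and $S(t)$ are continuous, and \eqref{e:sand} gives $\|f(t)-S(t)\|_{L^\infty}\to0$. Let $Z_t$ be the flow map from time $T$ to time $t$. Then $f(T)=f(t)\circ Z_t$ is the $L^\infty$ limit of the continuous functions $S(t)\circ Z_t$. So $f(T)$ has a continuous representative, and so does $f$. This proves Theorem \ref{t:exist}. \hfill$\blacksquare$

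\section{Universality of the critical collapse}\label{s:univ}

We need two further variational facts, which are proved in Section \ref{s:ground}.

\begin{prop}\label{p:var}\
\begin{enumerate}
\item[(i)] Let $g_j$ be admissible and critical, with $K(g_j)=K(Q)$ and $H(g_j)\to0$. Then $g_j\to Q$ in $L^1((1+|v|)\,dx\,dv)$.
\item[(ii)] There are $A,\delta,C>0$, with $\supp\rho_Q\subset\{r\le A\}$, such that the following holds. If $g$ is admissible and critical, $\lambda=K(Q)/K(g)$, and $\lambda H(g)\le\delta$, then
\[
\iint_{r>A\lambda}(\lambda^{-1}+|v|)\,g\le CH(g).
\]
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{t:univ}}

We use the conformal variables of Section \ref{s:exist} with parameter $1$ in place of $\ell$. Write $K(t)=K(f(t))$ and set
\[
\lambda(t)=\frac{K(Q)}{K(t)},\qquad g(t,y,w)=f(t,\lambda y,w/\lambda).
\]
Then $K(g)=K(Q)$ and $0\le H(g)=\lambda H(f)\le\lambda E$.

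\smallskip
\emph{Step 1: Concentration along a sequence.} By Proposition \ref{p:cauchy}(i),(ii), there are $t_j\to0$ with $\lambda(t_j)\to0$. Proposition \ref{p:var}(i) gives $g(t_j)\to Q$. Hence $f$ is equimeasurable with $Q$, and the mass of $f(t_j)$ in $\{r>a\}$ tends to $0$ for each $a>0$.

By finite speed of propagation, this mass bounds that of $f(t)$ in $\{r>t+a\}$ when $t>t_j$. Thus $\supp f(t)\subset\{r\le t\}$ for all $t$. On $[t/2,t]$ the speeds are bounded by a constant less than $1$, so in fact $\supp f(t)\subset\{r<t\}$.

Whenever $\lambda(t)$ is small, Proposition \ref{p:var}(ii) gives
\begin{equation}\label{e:tail1}
\iint_{r>A\lambda}(\lambda^{-1}+\jv)f\lesssim1 .
\end{equation}
Splitting the integrals at $r=A\lambda$, we deduce that, at $t=t_j$,
\[
G=\iint_{|y|\le A}y\cdot w\,g+O(t)\to0,\qquad J\lesssim\lambda+t\to0 .
\]
Since $0\le D\le M$, we may integrate Proposition \ref{p:cauchy}(iii) and \eqref{e:C} from $t=0$:
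\begin{equation}\label{e:Jint}
J(t)=Et^2-2\int_0^t(t-s)D(s)\,ds,\qquad\mathcal C(t)=2\int_0^tsD(s)\,ds .
\end{equation}

\emph{Step 2: Upper bound on the scale.} By the Cauchy--Schwarz inequality, \eqref{e:GN} and \eqref{e:Jint},
\[
\frac{M^4}4=\Big(\int m\,dm\Big)^2\le U(f)\int r\,m\,dm\le K(t)\,Et^2 .
\]
Therefore $\lambda(t)\lesssim t^2$. It follows that $g(t)\to Q$ as $t\to0$, and that \eqref{e:tail1} holds for all small $t$.

To estimate $D$, we consider three regions. The region $\{r\le A\lambda,\ |v|\le1/\lambda\}$ contributes $O(\lambda)$, because $f$ is bounded. The region $\{|v|>1/\lambda\}$ contributes at most $\lambda M$. The region $\{r>A\lambda\}$ contributes $O(\lambda)$, by \eqref{e:tail1}. So $D\lesssim t^2$, and
\begin{equation}\label{e:JC}
J=Et^2+O(t^4),\qquad0\le H(\tilde f)\le\mathcal C\lesssim t^4 .
\end{equation}

\emph{Step 3: An improved tail estimate.} The bound \eqref{e:tail1} would still allow a small amount of fast matter to carry a fixed fraction of $J$. We exclude this by passing to $\tilde f$. We have $U(f)=K(t)+O(1)$ and $t^2K(t)\gtrsim1$. Hence \eqref{e:tilde} and \eqref{e:JC} give
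\[
K(\tilde f)=U(\tilde f)+O(t^4)=t^2K(t)\big(1+O(t^2)\big).
\]
For small $t$, the scale $\tilde\lambda=K(Q)/K(\tilde f)$ thus satisfies $\tilde\lambda\le2\lambda/t^2\lesssim1$.

By Proposition \ref{p:var}(ii), the mass of $\tilde f$ in $\{R>A\tilde\lambda\}$ is $O(\tilde\lambda t^4)$. Since $R\ge r/t^2$, we obtain
\[
\iint_{r>2A\lambda}f\lesssim\lambda t^2 .
\]
As $r<t$ on the support, the region $\{r>2A\lambda\}$ contributes to $J$ at most
\[
C\lambda t^2\big(t^2(1+P)+Mt\big)\lesssim t^4(1+\lambda P).
\]
Because $g\to Q$, the region $\{r\le2A\lambda\}$ contributes $\lambda(J_Q+o(1))$. Comparing with \eqref{e:JC}, we arrive at
\begin{equation}\label{e:law}
Et^2=\lambda(t)\big(J_Q+o(1)\big)+O\big(t^4(1+\lambda(t)P(t))\big).
\end{equation}

\emph{Step 4: The blowup law.} Let $K^*(t)=\max_{[t,T]}K$, and let $s=s(t)\in[t,T]$ be a time at which this maximum is attained. Then $K^*(s)=K(s)$, and $s\to0$ as $t\to0$. Proposition \ref{p:cauchy}(ii) gives $P\lesssim K^*$, so that $\lambda(s)P(s)\lesssim1$. Applying \eqref{e:law} at time $s$, we get $\lambda(s)\gtrsim s^2$. Consequently
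\[
P(t)\lesssim K^*(t)=K(s)\lesssim s^{-2}\le t^{-2}.
\]
Hence $\lambda P\lesssim1$ at all small times, and \eqref{e:law} yields $\lambda(t)/t^2\to E/J_Q$.

Together with $g(t)\to Q$, this proves \eqref{e:profile} and the limit of $t^2K(t)$. The remaining rates follow from $K\le MP$ and $\lambda^{-3}\lesssim\|\rho_f\|_{L^\infty}\lesssim P^3$. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{t:smooth}}

Suppose that the solution is not global. By Theorem \ref{t:univ} and time reversal, $f_0$ is equimeasurable with $Q$. If $k=0$, then $Q$ is an indicator function, which contradicts the continuity of $f_0$.

Let $k>0$. By \eqref{e:Q}, for small $h$,
\[
|\{0<f_0\le h\}|=|\{-1-h^{1/k}\le|v|+\phi_Q<-1\}|\lesssim h^{1/k}.
\]
Choose a box $(a,b)\times\Sigma\subset\R\times\R^5$ on which $f_0>0$. For $z'\in\Sigma$, let $s\ge b$ be the first zero of $f_0(\cdot,z')$ to the right of the box. If $\delta<b-a$, then $0<f_0\le\omega(\delta)$ on $(s-\delta,s)\times\{z'\}$. Fubini's theorem gives $|\Sigma|\delta\lesssim\omega(\delta)^{1/k}$, contrary to the assumption.

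Finally, the gradient of a nonnegative $C^1$ function vanishes at its zeros. Thus $\omega(\delta)=o(\delta)$ for $C^1$ data and $\omega(\delta)=O(\delta^2)$ for $C^2$ data. Since $k<2$ always, and $k\le1$ when $\beta\ge2$, the last assertion follows. \hfill$\blacksquare$

\section{Ground states and coercivity}\label{s:ground}

We reduce the variational problem to one for the density, as in \cite{R}. Put $q=1+1/n$ and $c_k=\int(1-|v|)_+^k\,dv$. Introduce the Legendre dual functions
\[
\Psi(\rho)=\frac{n}{n+1}c_k^{-1/n}\rho^{q}\quad(\rho\ge0),\qquad
\Psi^*(u)=\frac{c_k}{n+1}u_+^{n+1}=\int\frac{(u-|v|)_+^{k+1}}{k+1}\,dv ,
\]
and let $I(\rho)=\int\Psi(\rho)\,dx$. All densities in this section are radial. We also use the formula $U(\sigma)=\frac12\int m_\sigma^2r^{-2}dr$ for signed densities $\sigma$.

\subsection{The sharp inequality}

The material of this subsection is essentially known \cite{LMR08,Y}. We include it because we need the density formulation and the case $\beta=\infty$.

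H\"older's inequality gives $m_\rho(r)\le\min(\|\rho\|_{L^1},C\|\rho\|_{L^q}r^{3/(n+1)})$. Since $n<5$, dominated convergence shows that $U$ is bounded on bounded subsets of $L^1\cap L^q$, and continuous there under weak $L^q$ convergence. The quotient
\[
U(\rho)\,\|\rho\|_{L^q}^{-(n+1)/3}\,\|\rho\|_{L^1}^{-(5-n)/3}
\]
is invariant under $\rho\mapsto a\rho(b\,\cdot)$. Normalizing both norms along a maximizing sequence, we see that it has a maximizer $\rho\ge0$.

Any maximizer solves $\rho=a(-\phi_\rho-b)_+^n$ with $a,b>0$, and so has compact support. It is also bounded. Indeed, $|\phi_\rho|\lesssim r^{-\alpha}$ near $0$ with $\alpha=\frac{n-2}{n+1}<\frac2{n-1}$. The equation improves $\alpha$ to $n\alpha-2$, up to a logarithm if this number is zero, and finitely many steps suffice.

After rescaling, $\psi=-\phi_\rho-1$ is therefore a regular radial solution of
\begin{equation}\label{e:LE}
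-\Delta\psi=4\pi c_k\psi_+^n,\qquad\psi(0)>0,\qquad\psi(\infty)=-1 .
\end{equation}
By ODE uniqueness, the regular radial solutions which are positive at $0$ are the functions $a\psi(a^{(n-1)/2}x)$, $a>0$. So \eqref{e:LE} has exactly one solution. We conclude that $Q=(\psi-|v|)_+^k$ is the unique nonzero admissible solution of \eqref{e:Q}, that $\rho_Q=c_k\psi_+^n$, and that the maximizers are exactly the functions $a\rho_Q(b\,\cdot)$.

Apply $v\cdot\nabla_v$ and $x\cdot\nabla_x$ to $(\psi-|v|)_+^{k+1}/(k+1)$ and integrate. With $I_Q=I(\rho_Q)$, this gives
\begin{equation}\label{e:poh}
K(Q)=U(Q)=3\int\Psi^*(\psi)=\frac3nI_Q .
\end{equation}

\begin{lemma}\label{l:sharp}
Let $g\ge0$ be spherically symmetric, with $\|g\|_{L^\beta}\le\|Q\|_{L^\beta}$. Then
\begin{equation}\label{e:two}
K(g)\ge K(Q)\Big(\frac{I(\rho_g)}{I_Q}\Big)^{n/3},\qquad
U(g)\le\Big(\frac{\|g\|_{L^1}}M\Big)^{\frac{2-k}3}K(Q)\Big(\frac{I(\rho_g)}{I_Q}\Big)^{n/3}.
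\end{equation}
If $\rho_g=\rho_Q$ and $K(g)=K(Q)$, then $g=Q$.
\end{lemma}

\begin{proof}
The second inequality states that $\rho_Q$ is a maximizer. For the first, let $k>0$. Young's inequality gives, for $a>0$ and $u\in\R$,
\[
(u-|v|)g\le\frac{ak}{k+1}g^\beta+\frac{a^{-k}}{k+1}(u-|v|)_+^{k+1}.
\]
We integrate in $v$, optimize in $u$ at each $x$, and integrate in $x$. This yields
\[
K(g)\ge a^{k/n}I(\rho_g)-\frac{ak}{k+1}\|g\|_{L^\beta}^\beta .
\]
Equality holds for $g=Q$ and $a=1$, so $\frac k{k+1}\|Q\|_{L^\beta}^\beta=\frac knI_Q$ by \eqref{e:poh}. The choice $a=(I(\rho_g)/I_Q)^{n/3}$ proves the claim. If $k=0$, then $g\le1$, and we start instead from $(u-|v|)g\le(u-|v|)_+$. The last assertion is the equality case in these pointwise inequalities, with $a=1$ and $u=\psi_+$.
\end{proof}

By homogeneity, \eqref{e:two} implies \eqref{e:GN}.

\begin{proof}[Proof of Proposition \ref{p:var}]
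(i) Let $g$ be a weak (weak-$*$ if $\beta=\infty$) limit point of $g_j$ in $L^\beta$. By \eqref{e:two}, $\rho_{g_j}$ is bounded in $L^q$. The bound on $K(g_j)$ gives tightness in $v$, so $\rho_{g_j}\rightharpoonup\rho_g$ along the subsequence. Hence $U(g)=U(Q)$, while
\[
\|g\|_{L^1}\le M,\qquad\|g\|_{L^\beta}\le\|Q\|_{L^\beta},\qquad K(g)\le K(Q).
\]
Now \eqref{e:two} forces $\|g\|_{L^1}=M$, $I(\rho_g)=I_Q$ and $K(g)=K(Q)$. So $\rho_g$ is a maximizer with the same norms as $\rho_Q$. It follows that $\rho_g=\rho_Q$, and then $g=Q$.

If $\beta<\infty$, the convergence is strong in $L^\beta$ by uniform convexity. If $\beta=\infty$, then $\|g_j-Q\|_{L^1}=2\iint Q(1-g_j)\to0$. In both cases a subsequence converges almost everywhere, and Scheff\'e's lemma concludes the proof.

(ii) By scaling we may take $\lambda=1$. Let $g_1=g\mathbf 1_{r\le A}$ and $\mu=\iint(g-g_1)$. Then $U(g)\le U(g_1)+M\mu/A$. By \eqref{e:GN} and concavity,
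\[
U(g_1)\le(1-c\mu)K(g_1),\qquad c=\frac{2-k}{3M}>0 .
\]
In particular $K(g_1)\ge K(Q)-\delta-M^2/A\ge K(Q)/2$, if $\delta$ is small and $A$ is large. Therefore
\[
H(g)\ge K(g-g_1)+\Big(\frac{cK(Q)}2-\frac MA\Big)\mu ,
\]
and it remains to take $A$ large.
\end{proof}

\subsection{Nondegeneracy}

For $\rho\ge0$ of mass $M$, the reduced energy
\[
\mathcal H(\rho)=K(Q)\big(I(\rho)/I_Q\big)^{n/3}-U(\rho)
\]
is nonnegative, and vanishes only at maximizers. Put $\sigma=\rho-\rho_Q$. Using \eqref{e:poh} and $\int\sigma=0$, we can write
\begin{equation}\label{e:exp}
\mathcal H(\rho)=B(\rho)+\Gamma\big(I(\rho)-I_Q\big)-U(\sigma),
\end{equation}
where
\[
B(\rho)=I(\rho)-I_Q-\int\psi\sigma,\qquad\Gamma(z)=\frac3nI_Q\Big[\Big(1+\frac z{I_Q}\Big)^{n/3}-1\Big]-z .
\]
Since $n\ge3$, we have $\Gamma\ge0$, and $\Gamma(z)=\kappa z^2+O(|z|^3)$ with $\kappa\ge0$.

Let $W=nc_k\psi_+^{n-1}$ and $\mathcal B=\{\psi>0\}$. Let $X$ be the space of radial $\tau$ which vanish outside the ball $\mathcal B$ and satisfy $\int_{\mathcal B}\tau^2/W<\infty$ and $\int\tau=0$. The second variation of $\mathcal H$ is
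\[
\mathcal A(\tau)=\frac12\int_{\mathcal B}\frac{\tau^2}W+\kappa\Big(\int\psi\tau\Big)^2-U(\tau).
\]
We find its kernel by reducing the nonlocal equation to an ODE, as is done for the Hartree equation in \cite{L,KLR09}.

\begin{lemma}\label{l:nondeg}
If $\tau\in X$, $\int|x|^2\tau=0$ and $\mathcal A(\tau)\le0$, then $\tau=0$.
\end{lemma}

\begin{proof}
For bounded $\tau\in X$ with compact support in $\mathcal B$, we have
\[
0\le\mathcal H(\rho_Q+s\tau)=s^2\mathcal A(\tau)+o(s^2).
\]
By density, $\mathcal A\ge0$ on $X$. The given $\tau$ therefore minimizes $\mathcal A$ on $X$. So $\xi=\tau/W$ satisfies
\[
\xi+2\kappa\Big(\int\psi\tau\Big)\psi+\phi_\tau=\text{const}\qquad\text{in }\mathcal B .
\]
Since $\tau\in L^2$, the function $\xi$ is continuous, and hence $C^2$. With $L=-\Delta-4\pi W$, it follows that $L\xi$ is a multiple of $\psi^n$.

By \eqref{e:LE}, we have in $\mathcal B$
\[
L\psi=4\pi c_k(1-n)\psi^n,\qquad L(r\psi')=8\pi c_k\psi^n .
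\]
We can thus choose $a,b$ so that $\xi-a\psi-br\psi'$ vanishes at $0$ and is annihilated by $L$. By ODE uniqueness it vanishes identically. This means that $\tau=an\rho_Q+br\rho_Q'$. The conditions $\int\tau=\int|x|^2\tau=0$ read $an=3b$ and $an=5b$. Hence $\tau=0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:coer}}

We enlarge $A$ so that the box $\{|y|,|w|\le A\}$ contains $\supp Q$. Constants may depend on $A$.

\smallskip
\emph{Step 1: The density.} Let $\rho=\rho_g$, which is bounded in terms of $A$. We have $\Psi'(\rho_Q)=\psi_+$, and $\rho_Q=0$ where $\psi<0$. Also $\Psi''$ has a positive lower bound on bounded subsets of $(0,\infty)$. Hence $\|\sigma\|_{L^2}^2\lesssim B(\rho)$. By Lemma \ref{l:sharp}, $\mathcal H(\rho)\le H(g)$. The estimate for the density will thus follow from
\begin{equation}\label{e:BH}
B(\rho)\lesssim\mathcal H(\rho).
\end{equation}

Suppose that \eqref{e:BH} fails. Then there are such densities $\rho_j=\rho_Q+\sigma_j$ with $s_j^2=B(\rho_j)>0$ and $\mathcal H(\rho_j)=o(s_j^2)$. The $s_j$ are bounded, so any weak $L^2$ limit point of $\rho_j$ is a zero of $\mathcal H$. It has the mass and the second moment of $\rho_Q$, and therefore equals $\rho_Q$. Thus $U(\sigma_j)\to0$, and \eqref{e:exp} gives $s_j\to0$.

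Along a subsequence, $\tau_j=\sigma_j/s_j$ converges weakly in $L^2(\{|y|\le A\})$ to some $\tau$ with $\int\tau=\int|y|^2\tau=0$. We have $U(\tau_j)\to U(\tau)$, and
\[
\frac{I(\rho_j)-I_Q}{s_j}=s_j+\int\psi\tau_j\to\int\psi\tau .
\]
Dividing \eqref{e:exp} by $s_j^2$, we obtain in the limit
\begin{equation}\label{e:lim}
1+\kappa\Big(\int\psi\tau\Big)^2-U(\tau)=0 .
\end{equation}
In particular $\tau\ne0$.

Next, let $\xi$ be bounded with compact support. Young's inequality for $\Psi$ and $\Psi^*$ gives
\[
B(\rho_j)\ge s_j\int\xi\sigma_j-\int\big[\Psi^*(\psi+s_j\xi)-\Psi^*(\psi)-s_j\xi\rho_Q\big].
\]
Dividing by $s_j^2$ and passing to the limit, we find $1\ge\int\xi\tau-\frac12\int W\xi^2$. Since $\xi$ is arbitrary, $\tau\in X$ and $\frac12\int_{\mathcal B}\tau^2/W\le1$. With \eqref{e:lim}, this gives $\mathcal A(\tau)\le0$, which contradicts Lemma \ref{l:nondeg}. So \eqref{e:BH} holds.

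\smallskip
\emph{Step 2: The distribution function.} We use a quantitative bathtub argument, of the kind found in \cite{Le}. Let $e_Q=|w|+\phi_Q(y)$. By \eqref{e:poh} and Step 1,
\[
\iint e_Q(g-Q)=H(g)+U(\sigma)\lesssim H(g).
\]
For $0<h<\|Q\|_{L^\infty}$, the set $\{Q>h\}$ has the form $\{e_Q<c_h\}$, and it has the same measure as $\{g>h\}$. Let $\Delta_h$ be the symmetric difference of these two sets. The layer cake formula gives
\[
\iint e_Q(g-Q)=\int dh\iint_{\Delta_h}|e_Q-c_h|,\qquad\|g-Q\|_{L^1}=\int|\Delta_h|\,dh .
\]
Inside our box, the set $\{|e_Q-c_h|<\eta\}$ has measure at most $C\eta$. Taking $\eta=|\Delta_h|/(2C)$, we get $\iint_{\Delta_h}|e_Q-c_h|\gtrsim|\Delta_h|^2$. The Cauchy--Schwarz inequality in $h$ now yields $\|g-Q\|_{L^1}^2\lesssim H(g)$. \hfill$\blacksquare$

\section{Cauchy theory and virial identities}\label{s:cauchy}

We prove Proposition \ref{p:cauchy}. For classical solutions, parts (i) and (ii) go back to \cite{GS}. Part (iii) is a rewriting of the virial identities of \cite{GS}, which are collected in \cite[Section 2]{KTZ}.

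\subsection{Local existence}

If $\rho\le A$ is radial, the field $m_\rho x/r^3$ has Lipschitz constant at most $CA$ and size at most $CA^{2/3}\|\rho\|_{L^1}^{1/3}$. It is $C^1$ if $\rho$ is continuous.

Let $\rho_1,\rho_2\le A$ be radial, and suppose that they are the images of one measure under two maps which differ by at most $\delta$. Then $m_1(r)\le m_2(r+\delta)$, and conversely. Thus $|m_1-m_2|\lesssim A\min(\delta(r+\delta)^2,r^3)$, and so
\begin{equation}\label{e:lip}
\|\nabla\phi_{\rho_1}-\nabla\phi_{\rho_2}\|_{L^\infty}\le CA\delta .
\end{equation}

Consider the map which sends a bounded, continuous, radial field, Lipschitz in $x$, to the field of the datum $f_0$ transported by it. On a short time interval the momenta stay below $P(0)+1$, which bounds the density. By \eqref{e:lip} and Gronwall's lemma, the map is a contraction for the supremum norm on a set of fields with fixed size and Lipschitz bounds. The length of the interval depends only on $\|f_0\|_{L^1}$, $\|f_0\|_{L^\infty}$ and $P(0)$.

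This gives existence and the continuation criterion, and the same estimate gives uniqueness. Lipschitz continuity in time is \eqref{e:lip} with $\delta=|t-t'|$. Continuous data give a continuous density, hence a $C^1$ flow. This proves (i).

\subsection{Control of the momenta}

Let $P_*=\sup_{[t_1,t_2]}P$. We have $\rho_f\lesssim P_*^3$ and, by interpolation, $\|\rho_f\|_{L^{4/3}}\lesssim K_*^{3/4}$. Therefore
\[
m(t,r)\le\bar m(r):=C\min\big(P_*^3r^3,\,K_*^{3/4}r^{3/4}\big),
\]
\[
\Lambda:=\sup_r\frac{\bar m}r+\int_0^\infty\frac{\bar m}{r^2}\,dr\lesssim K_*^{2/3}P_*^{1/3}.
\]
Along a characteristic,
\begin{equation}\label{e:ode}
\frac d{dt}\jv=-\frac m{r^2}\dot r,\qquad\frac d{dt}(x\cdot v)=\jv-\frac1{\jv}-\frac mr .
\end{equation}
On a time interval where $\jv>\Lambda+1$, the quantity $x\cdot v$ is increasing. Hence $r$ has at most two intervals of monotonicity there, and $\jv$ varies by at most $2\Lambda$. It follows that $P_*\le1+P(t_2)+3\Lambda$. Young's inequality then gives (ii).

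\subsection{The virial identities}

For $\theta(r)=1/r$ and for $\theta(r)=r$, we write
\[
\int\theta\,m\,dm=\frac12\iint\theta\big(\max(r,r')\big)\,dm(r)\,dm(r')
\]
and differentiate along pairs of characteristics. This is legitimate because the density is bounded: $r\ne r'$ almost everywhere, and $\max(r,r')^{-2}$ is integrable. We obtain
\[
\frac d{dt}\int\theta\,m\,dm=\iint\theta'(r)\,\dot r\,m\,f .
\]
The choice $\theta=1/r$ and the first equation in \eqref{e:ode} give $\dot E=0$. The second equation in \eqref{e:ode} gives $\dot G=E-D$. Finally,
\[
\frac d{dt}\iint r^2\jv f=2G-\iint\dot r\,m\,f ,
\]
and the choice $\theta=r$ cancels the last term. Hence $\dot J=2G$, which proves (iii). \hfill$\blacksquare$

\begin{thebibliography}{99}

\bibitem{BCD} V. Banica, R. Carles and T. Duyckaerts, \emph{Minimal blow-up solutions to the mass-critical inhomogeneous NLS equation}, Comm. Partial Differential Equations \textbf{36} (2011), 487--531.

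\bibitem{GS} R. T. Glassey and J. Schaeffer, \emph{On symmetric solutions of the relativistic Vlasov--Poisson system}, Comm. Math. Phys. \textbf{101} (1985), 459--473.

\bibitem{KTZ} M. K.-H. Kiessling and A. S. Tahvildar-Zadeh, \emph{On the relativistic Vlasov--Poisson system}, Indiana Univ. Math. J. \textbf{57} (2008), 3177--3207; arXiv:0708.1760.

\bibitem{KLR09} J. Krieger, E. Lenzmann and P. Rapha\"el, \emph{On stability of pseudo-conformal blowup for $L^2$-critical Hartree NLS}, Ann. Henri Poincar\'e \textbf{10} (2009), 1159--1205.

\bibitem{KLR13} J. Krieger, E. Lenzmann and P. Rapha\"el, \emph{Nondispersive solutions to the $L^2$-critical half-wave equation}, Arch. Ration. Mech. Anal. \textbf{209} (2013), 61--129.

\bibitem{Le} M. Lemou, \emph{Extended rearrangement inequalities and applications to some quantitative stability results}, Comm. Math. Phys. \textbf{348} (2016), 695--727.

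\bibitem{LMR07} M. Lemou, F. M\'ehats and P. Rapha\"el, \emph{Uniqueness of the critical mass blow up solution for the four dimensional gravitational Vlasov--Poisson system}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{24} (2007), 825--833.

\bibitem{LMR08} M. Lemou, F. M\'ehats and P. Rapha\"el, \emph{Stable self-similar blow up dynamics for the three dimensional relativistic gravitational Vlasov--Poisson system}, J. Amer. Math. Soc. \textbf{21} (2008), 1019--1063.

\bibitem{LMR09} M. Lemou, F. M\'ehats and P. Rapha\"el, \emph{Stable ground states for the relativistic gravitational Vlasov--Poisson system}, Comm. Partial Differential Equations \textbf{34} (2009), 703--721.

\bibitem{L} E. Lenzmann, \emph{Uniqueness of ground states for pseudorelativistic Hartree equations}, Anal. PDE \textbf{2} (2009), 1--27.

\bibitem{M90} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. \textbf{129} (1990), 223--240.

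\bibitem{M93} F. Merle, \emph{Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power}, Duke Math. J. \textbf{69} (1993), 427--454.

\bibitem{RS} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. \textbf{24} (2011), 471--546.

\bibitem{R} G. Rein, \emph{Reduction and a concentration-compactness principle for energy-Casimir functionals}, SIAM J. Math. Anal. \textbf{33} (2002), 896--912.

\bibitem{Y} B. Young, \emph{Optimal $\mathfrak L^\beta$-control for the global Cauchy problem of the relativistic Vlasov--Poisson system}, Transport Theory Statist. Phys. \textbf{40} (2011); arXiv:1011.2265.

\end{thebibliography}

\end{document}
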